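\documentclass[11pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ux}{\underline{x}}
\DeclareMathOperator{\sq}{sq}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{The Erd\H{o}s discrepancy problem for products of two shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We determine all completely multiplicative $g:\N\to\{\pm1\}$ and all $h\ge1$ for which $\sum_{n\le x}g(n)g(n+h)$ is bounded. In particular, the sum $\sum_{n\le x}\lambda(n)\lambda(n+1)$ is unbounded, where $\lambda$ is the Liouville function. This answers a question of Klurman and Ter\"av\"ainen. We also prove a discrepancy theorem for sequences of signs that need not be multiplicative.
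\end{abstract}

\section{Introduction}
Let $g:\N\to\{\pm1\}$ be completely multiplicative. As part of his solution of the Erd\H{o}s discrepancy problem, Tao \cite{TaoEDP} showed that $\sum_{n\le x}g(n)$ is unbounded. Klurman \cite{Klurman} then found all multiplicative functions with values $\pm1$ whose partial sums are bounded. For $h\ge1$ define
\begin{equation}\label{eq:C}
C(x;g,h):=\sum_{n\le x}g(n)g(n+h).
\end{equation}
In 2018 Klurman and Ter\"av\"ainen asked whether $C(x;g,1)$ is unbounded for every completely multiplicative $g$ of modulus one. They pointed out that even
\[
\limsup_{x\to\infty}|C(x;\lambda,1)|\ge5
\]
was not known for the Liouville function $\lambda$: see \cite[\S1.3 and Problem~1]{Fr}.

Frantzikinakis \cite{Fr} proved unboundedness when the terms of \eqref{eq:C} are multiplied by a weight such as $\exp(2\pi i\alpha n^2)$ with $\alpha$ irrational, and noted that his method does not treat the unweighted sum. Upper bounds have advanced considerably, from Tao's logarithmically averaged estimate \cite{Tao2} to the recent preprints \cite{Lichtman,OpenAI}. These give no lower bound. The mean square of \eqref{eq:C} over short intervals involves correlations of order four, and we know of no evaluation of those for $\lambda$ in the literature.

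Our main result decides the question for every $g$ and $h$. Write $\chi_{-4}(n)=(\frac{-4}{n})$ and $\chi_{-8}(n)=(\frac{-8}{n})$.

\begin{theorem}\label{th:class}
Let $g:\N\to\{\pm1\}$ be completely multiplicative and let $h\ge1$. Then $C(x;g,h)$ is bounded if and only if either
\begin{enumerate}
\item[(i)] $g(n)=\chi_{-4}(n)$ for all odd $n$, and $h$ is odd; or
\item[(ii)] $g(n)=\chi_{-8}(n)$ for all odd $n$, and $4\nmid h$.
\end{enumerate}
\end{theorem}

\begin{corollary}
For every $h\ge1$ we have $\limsup_{x\to\infty}|C(x;\lambda,h)|=\infty$.
\end{corollary}

It is easy to see that there are exceptions, since in case (i) we have $g(2m-1)+g(2m+1)=0$. The substance of Theorem~\ref{th:class} is that only four functions are exceptional.

Klurman and Ter\"av\"ainen also posed their problem for arbitrary sequences. Here no reduction to multiplicative functions is available, as is explained after \cite[Problem~1]{Fr}. We show that information on correlations of order two is nevertheless enough. Recall that finite sets $\Phi_i\subset\N$ form a \emph{multiplicative F{\o}lner sequence} if $|q\Phi_i\cap\Phi_i|/|\Phi_i|\to1$ for each $q\in\N$.

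\begin{theorem}\label{th:general}
Let $a:\N\to\{\pm1\}$ be any sequence. Suppose that, for some multiplicative F{\o}lner sequence, the limits
\[
c(m,n):=\lim_{i\to\infty}\frac1{|\Phi_i|}\sum_{d\in\Phi_i}a(dm)a(dn)
\]
exist and satisfy $\sum_{n\le N}c(n,n+j)/n=o(\log N)$ for each $j\ge1$. Then, for every $h\ge1$,
\[
\sup_{d,N}\Bigl|\sum_{n\le N}a(dn)\,a(d(n+h))\Bigr|=\infty.
\]
\end{theorem}

We use the systems of arithmetic progressions with prime steps introduced by Frantzikinakis and Host \cite{FH1}. The additional ingredient is that a bounded sum returns to its extreme values on both sides of any point, which usually forces the sign at that point.

In \S\ref{sec:prelim} we make this observation precise and collect the results that we quote. In \S\ref{sec:pret} we prove Theorem~\ref{th:class} when $g$ is close to a Dirichlet character. In \S\ref{sec:local} we show that forced signs are locally constant. We apply this in \S\ref{sec:unb} to prove Theorem~\ref{th:general}, which gives the remaining case of Theorem~\ref{th:class}.

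Throughout, $h$ is fixed, $p$ is prime, and $\|t\|$ is the distance from $t$ to the nearest integer. We put $\Omega=\{\pm1\}^{\Z}$, and write $S$ for the left shift on any space of sequences. The \emph{square wave} $\sq:\R/\Z\to\{\pm1\}$ equals $1$ on $[0,\frac12)$ and $-1$ on $[\frac12,1)$. A \emph{system} is an invertible measure-preserving transformation of a standard probability space. Compact groups are abelian and metrisable, and carry Haar probability measure.

\section{Preliminary results}\label{sec:prelim}

For $\omega\in\Omega$ and an interval $I\subset\Z$, let
\[
M_I(\omega):=\sup\Bigl\{\Bigl|\sum_{j=k}^{l}\omega_j\omega_{j+h}\Bigr| : k\le l,\ [k,l+h]\subset I\Bigr\},
\]
with $\sup\emptyset=0$. This depends only on the restriction of $\omega$ to $I$. We write $M=M_{\Z}$.

\begin{lemma}[forcing]\label{lem:force}
Let $m\ge1$. Suppose that $\omega,\omega'\in\Omega$ agree for $0<|j|\le K$, that $\omega_0\ne\omega_0'$, and that
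\[
M(\omega),\,M(\omega')\le m,\qquad M_{[-K,-1]}(\omega),\,M_{[1,K]}(\omega)\ge m.
\]
Then $\omega_{-h}=-\omega_h$.
\end{lemma}
\begin{proof}
Put $s(n)=\sum_{-K\le j<n}\omega_j\omega_{j+h}$ for $-K\le n\le K-h+1$, and define $s'$ similarly. The oscillation of $s$ is at most $m$, and it is at least $m$ on each of $[-K,-h]$ and $[1,K-h+1]$. Hence $s$ has the same maximum on these two intervals. The same is true of $s'$. Now $s'-s$ vanishes on the first interval and equals $(\omega_0'-\omega_0)(\omega_{-h}+\omega_h)$ on the second, so this product is zero.
\end{proof}

We call $g$ \emph{pretentious} if $\sum_{g(p)\ne\chi(p)}1/p<\infty$ for some real primitive character $\chi$. The next lemma is \cite[Cor.~1.5]{Tao2} combined with \cite[App.~C]{MRT}.

\begin{lemma}[Tao]\label{lem:Tao}
If $g:\N\to\{\pm1\}$ is multiplicative and not pretentious, then $\sum_{n\le N}g(n)g(n+j)/n=o(\log N)$ for each $j\ge1$.
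\end{lemma}

We also need the identity given by the entropy decrement argument of \cite[Thm.~3.6]{TT}, in the form recorded for general sequences in \cite[Thm.~3.2]{FH2}.

\begin{lemma}[Tao--Ter\"av\"ainen]\label{lem:TT}
Let $b\in\Omega$, let $J\subset\Z$ be finite, and let $N_k\to\infty$. Suppose that, for every $p$, the limits
\[
\lim_{k\to\infty}\frac1{\log N_k}\sum_{n\le N_k}\frac1n\prod_{j\in J}b(pn+pj),\qquad
\lim_{k\to\infty}\frac1{\log N_k}\sum_{n\le N_k}\frac1n\prod_{j\in J}b(n+pj)
\]
exist. If $\delta_p$ is their difference, then $\sum_{p\le P}|\delta_p|/p=o(\log\log P)$.
\end{lemma}

Let $(X,\mu,T)$ be an ergodic system. Its Kronecker factor $\pi:X\to Z$ is a rotation on a compact group $Z=Z_1$, whose identity component we denote by $Z^0$. The factor $R=Z/Z^0$ is generated by the eigenfunctions whose eigenvalues are roots of unity. Let $Z_2$ be the Conze--Lesigne factor. Its structure is given in \cite[\S8]{HK}.

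\begin{lemma}[Host--Kra]\label{lem:HK}
There is a compact connected group $U$ such that $Z_2=Z\times U$, and translation by $U$ in the second coordinate commutes with $T$. Moreover, $Z_2$ is an inverse limit of ergodic nilsystems $G/\Gamma$, on each of which $U$ acts through a continuous homomorphism $U\to G$.
\end{lemma}

Following \cite[Def.~3.8]{FH1}, define a measure $\nu$ on the sequences $\ux=(x_j)\in X^{\Z}$ by
\begin{equation}\label{eq:nu}
\int\prod_{j\in J}F_j(x_j)\,d\nu=\lim_{P\to\infty}\frac1{\#\{p\le P\}}\sum_{p\le P}\int\prod_{j\in J}F_j(T^{pj}x)\,d\mu(x),
\end{equation}
for finite $J$ and bounded $F_j$. The limit exists by \cite{FHK,WZ}. Define $\nu_{W,b}$ in the same way, averaging over all integers congruent to $b$ modulo $W$ instead of over primes. Then, on such products,
\begin{equation}\label{eq:W}
\nu=\lim_{W}\frac1{\varphi(W)}\sum_{\substack{b\bmod W\\ (b,W)=1}}\nu_{W,b},
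\end{equation}
where $W$ runs through the primorials: see \cite[\S4]{FH1}.

By definition, $\nu$ is $S$-invariant, its marginals equal $\mu$, and its construction commutes with passage to a factor. It is also invariant under the diagonal action of any automorphism of $(X,\mu)$ that commutes with $T$.

\begin{lemma}\label{lem:nu}
\begin{enumerate}
\item[(a)] If $|J|=2$, then \eqref{eq:nu} is unchanged when each $F_j$ is replaced by $\E(F_j|R)$.
\item[(b)] If $s\in\{1,2\}$ and $|J|\le s+2$, then \eqref{eq:nu} is unchanged when each $F_j$ is replaced by $\E(F_j|Z_s)$.
\item[(c)] If $X=Z$, then $\nu$ is the law of $(x+j\beta)_{j\in\Z}$, where $x$ is uniform on $Z$, and $\beta$ is independent of $x$ with a $Z^0$-invariant law.
\end{enumerate}
\end{lemma}
\begin{proof}
The mean of $\exp(2\pi ip\theta)$ over primes exists for all $\theta$, and by Vinogradov's theorem it is zero for irrational $\theta$. This gives (a) by the spectral theorem. It also gives (c), since a character of $Z$ that is nontrivial on $Z^0$ has infinite order. Part (b) holds for each $\nu_{W,b}$ by \cite[\S12]{HK}, and so for $\nu$ by \eqref{eq:W}.
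\end{proof}

\section{The pretentious case}\label{sec:pret}

In this section $g$ is completely multiplicative and pretentious. Factor the corresponding character as $\chi=\prod_p\chi_p$, where the conductor of $\chi_p$ is a power of $p$. Define a character $g_p:\mathbb{Q}_p^\times\to\{\pm1\}$ by
\[
g_p(u)=\chi_p(u)\quad(u\in\Z_p^\times),\qquad g_p(p)=g(p)\prod_{p'\ne p}\chi_{p'}(p).
\]
Then $g(n)=\prod_pg_p(n)$. The set $\mathcal P$ of primes for which $g_p$ is nontrivial satisfies $\sum_{p\in\mathcal P}1/p<\infty$. If $p\in\mathcal P$, then $g_p$ takes each sign on a set of positive measure in every neighbourhood of $0$.

\begin{lemma}\label{lem:oneprime}
If $C(x;g,h)$ is bounded, then $\mathcal P$ consists of one prime $p$, and $g_p(-1)=-1$.
\end{lemma}
\begin{proof}
If $\mathcal P$ is empty then $g=1$, and the sum is unbounded. So we may fix $p\in\mathcal P$.

The product $G(r)=\prod_{p'}g_{p'}(r_{p'})$ has only finitely many factors different from $1$ for almost every $r\in\prod_{p'}\Z_{p'}$. Put $\omega(r)=(G(r+j))_{j\in\Z}$. By the Chinese remainder theorem and the convergence of $\sum_{p'\in\mathcal P}1/p'$, each finite word occurs in $g$ with density equal to its probability in $\omega(r)$. Hence $M(\omega(r))$ is essentially bounded. Since $r\mapsto r+1$ is ergodic, it equals a constant $m$ almost everywhere.

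Write $r=(r_p,r')$ and $G(r)=g_p(r_p)G'(r')$, and put $w_j=g_p(j)G'(r'+j)$ for $j\ne0$. As $g_p$ is locally constant away from $0$, there are an integer $l$, a ball $k_0+p^e\Z_p$, and a set $E$ of positive measure, such that $M_{[0,l]}(\omega(r))=m$ whenever $r_p$ is in the ball and $r'\in E$. Translation by $p^e$ is ergodic on $\prod_{p'\ne p}\Z_{p'}$. Thus, for almost every $r'$, there are infinitely many $k\equiv k_0\pmod{p^e}$ of each sign with $r'+k\in E$. It follows that $M_{[-K,-1]}(w)$ and $M_{[1,K]}(w)$ are at least $m$ for some $K=K(r')$.

If $r_p$ is close enough to $0$, then $\omega(r)$ agrees with $w$ for $0<|j|\le K$. Both values of $G(r)$ occur for sets of such $r_p$ of positive measure. Lemma~\ref{lem:force} now gives $w_{-h}=-w_h$, that is,
\begin{equation}\label{eq:Gprime}
G'(r'+h)=-g_p(-1)\,G'(r'-h)\quad\text{for almost every }r'.
\end{equation}
Hence $G'$ is invariant under the closed subgroup generated by $4h$. So $g_{p'}$ is almost everywhere constant on $4h\Z_{p'}$ for each $p'\ne p$, and therefore $\mathcal P=\{p\}$. Now $G'=1$, and \eqref{eq:Gprime} gives $g_p(-1)=-1$.
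\end{proof}

\begin{lemma}\label{lem:pret}
Theorem $\ref{th:class}$ holds if $g$ is pretentious.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:oneprime} we may suppose that $g=g_p$ and $g_p(-1)=-1$; the functions in (i) and (ii) are of this form. Fix a large $e$. If $p^e\mid n$ then $g(n-h)=-g(n+h)$, so the terms of \eqref{eq:C} with indices $n-h$ and $n$ cancel. The remaining terms are periodic. Thus
\[
C(x;g,h)=I(h)x+O(1),\qquad I(h)=\int_{\Z_p}g_p(r)g_p(r+h)\,dr.
\]
Let $p^v\,\|\,h$. On scaling $r$ we see that $p^v\Z_p$ contributes $p^{-v}I(1)$ to $I(h)$. Elsewhere we write the integrand as $\chi_p(1+h/r)$.

If $p$ is odd, then $\chi_p$ is the Legendre symbol. The classes $r\equiv0,-1\pmod p$ contribute nothing to $I(1)$, and the others contribute $-1/p$. Hence $I(h)=1-p^{-v}-p^{-v-1}\ne0$.

If $p=2$, then $\chi=\chi_2$ is $\chi_{-4}$ or $\chi_{-8}$. For $r=2^ju$, with $j\ge1$ and $u$ a unit, we have $g_2(r)g_2(r+1)=g(2)^j\chi(u^{-1}+2^j)$. This has mean zero in $u$. The symmetry $r\mapsto-1-r$ deals with odd $r$, and so $I(1)=0$. Therefore
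\[
I(h)=\sum_{k=1}^v2^{k-v-1}e_k,
\]
where $e_k$ is the mean of $\chi(1+2^ku)$ over units $u$. For $\chi_{-4}$ the $e_k$ are $-1,1,1,\ldots$, so $I(h)=1-3\cdot2^{-v}\ne0$ when $v\ge1$. For $\chi_{-8}$ they are $0,-1,1,1,\ldots$, so $I(h)=1-6\cdot2^{-v}\ne0$ when $v\ge2$. In the other cases $I(h)=0$.
\end{proof}

\section{Local constancy of forced signs}\label{sec:local}

In this section $(X,U)$ is either $(Z_2,U)$, as in Lemma~\ref{lem:HK}, or $(Z,Z^0)$. We take a compact metric model of $X$ on which $U$ acts continuously. Write $u\ux=(ux_j)_j$, and let $\nu=\int\nu_x\,d\mu(x)$ be the disintegration of $\nu$ over $x_0$.

\begin{lemma}\label{lem:inv}
If $\Theta\in L^2(\nu)$ is $S$-invariant and $u\in U$, then $\Theta(u\ux)=\Theta(\ux)$ almost everywhere.
\end{lemma}
\begin{proof}
We first show that $L_u:(x_j)\mapsto(u^jx_j)$ preserves $\nu$. For $X=Z$ this follows from Lemma~\ref{lem:nu}(c). For $X=Z_2$ it suffices, by Lemma~\ref{lem:HK} and \eqref{eq:W}, to treat $\nu_{W,b}$ on an ergodic nilsystem $G/\Gamma$, with $u$ in the identity component of $G$.

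By a theorem of Ziegler \cite{Ziegler} (see also \cite[Thm.~5.4]{BHK}), the measure $\nu_{1,0}$ of an ergodic nilsystem is Haar measure on its Hall--Petresco nilmanifold, and so is preserved by $L_u$. Apply this to an ergodic component of $G/\Gamma\times\Z/W\Z$, which is a union of connected components and is again an ergodic nilsystem. The event that the coordinates of $x_1$ and $x_0$ in $\Z/W\Z$ differ by $b$ is $L_u$-invariant. Conditioning on it and projecting to $G/\Gamma$ gives $\nu_{W,b}$, which is therefore invariant too.

Now $U$ acts on the space of $S$-invariant functions. If the lemma is false, this space contains some $\Theta\ne0$ with $\Theta(u\ux)=\xi(u)\Theta(\ux)$ for a nontrivial character $\xi$. Since $L_uS=u^{-1}SL_u$, the function $\Theta\circ L_u$ is an eigenfunction of $S$ with eigenvalue $\overline{\xi(u)}$. As $U$ is connected, $S$ then has uncountably many eigenvalues. This is impossible, because $L^2(\nu)$ is separable.
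\end{proof}

Given a Borel function $f:X\to\{\pm1\}$, we write $\omega=\omega(\ux)=(f(x_j))_{j\in\Z}$.

\begin{lemma}\label{lem:local}
Suppose that $M(\omega)$ is essentially bounded with respect to $\nu$, and put
\[
\gamma(x,u)=\nu_x\{\ux: f(ux_{-h})=f(ux_h)\}.
\]
For almost every $x$ the function $\gamma(x,\cdot)$ is continuous, and every $u_0$ with $\gamma(x,u_0)>0$ has a neighbourhood on which $u\mapsto f(ux)$ is almost everywhere constant.
\end{lemma}
\begin{proof}
The group $U$ acts trivially on $R$. By Lemma~\ref{lem:nu}(a), the pairs $(x_0,ux_j)$ and $(x_0,x_j)$ have the same law when $j\ne0$. Using a countable dense set of $u$, we find that the law of $x_j$ under $\nu_x$ is $U$-invariant for almost every $x$. For such $x$,
\begin{equation}\label{eq:cont}
u\mapsto f(ux_j)\ \text{ is continuous from $U$ to $L^1(\nu_x)$}\qquad(j\ne0).
\end{equation}
In particular $\gamma(x,\cdot)$ is continuous.

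Next we prove an ergodic theorem that is uniform in $u$. Let $\Psi(\ux)$ be a polynomial in $f(x_0),\ldots,f(x_l)$. Put $A_K\Psi=K^{-1}\sum_{k=1}^K\Psi\circ S^k$, and denote the limit of such averages in $L^2(\nu)$ by a star. We claim that
\begin{equation}\label{eq:unif}
\int\sup_{u\in U}\bigl\|(A_K\Psi)\circ u-\Psi^*\bigr\|_{L^1(\nu_x)}\,d\mu(x)\to0\qquad(K\to\infty).
\end{equation}
Convolve $f$ with a suitable nonnegative trigonometric polynomial on $U$, to obtain $\tilde f$ with $|\tilde f|\le1$ and $\|f-\tilde f\|_1<\varepsilon$. Let $\tilde\Psi$ be the same polynomial in $\tilde f$. The $U$-invariance of the marginals of $\nu_x$ gives
\[
\sup_u\bigl\|(A_K\Psi-A_K\tilde\Psi)\circ u\bigr\|_{L^1(\nu_x)}\ll_\Psi\frac1K\sum_{k=1}^K\sum_{j=0}^l\int|f-\tilde f|(x_{k+j})\,d\nu_x .
\]
The integral of this over $x$ is $O_\Psi(\varepsilon)$, and so is $\|\Psi^*-\tilde\Psi^*\|_1$. Now $\tilde\Psi$ is a finite sum of functions $\Psi_\xi$ with $\Psi_\xi\circ u=\xi(u)\Psi_\xi$, and Lemma~\ref{lem:inv} shows that $\Psi_\xi^*=0$ for $\xi\ne1$. Hence
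\[
(A_K\tilde\Psi)\circ u-\tilde\Psi^*=\sum_\xi\xi(u)\,(A_K\Psi_\xi-\Psi_\xi^*),
\]
and \eqref{eq:unif} follows from the mean ergodic theorem. The same proof applies to the averages of $\Psi\circ S^{-k}$ over $l<k\le l+K$.

Put $m(\ux)=M(\omega(\ux))$, and let $\Psi_{l,m}$ be the indicator function of the event $M_{[0,l]}(\omega)\ge m$. Every shift of $\Psi_{l,m}$ vanishes almost everywhere on the set where $\Psi_{l,m}^*=0$. So, for almost every $\ux$, there is an $l$ with $\Psi^*_{l,m(\ux)}(\ux)>0$. Apply \eqref{eq:unif} and its backward version to each $\Psi_{l,m}$, passing to subsequences on which the integrands tend to zero almost everywhere. We deduce that, for almost every $x$ and \emph{every} $u$,
\begin{equation}\label{eq:extreme}
M_{(-\infty,-1]}(\omega(u\ux)),\ M_{[1,\infty)}(\omega(u\ux))\ \ge\ m(\ux)\qquad\nu_x\text{-a.e.}
\end{equation}
Also $m(\ux)$ is $S$-invariant. By Lemma~\ref{lem:inv} and Fubini's theorem, for almost every $x$ and almost every $u$,
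\begin{equation}\label{eq:same}
M(\omega(u\ux))=m(\ux)\qquad\nu_x\text{-a.e.}
\end{equation}

Fix an $x$ with all these properties, and suppose that $\gamma(x,u_0)>0$. By \eqref{eq:extreme} there are integers $m,K$, a word $w=(w_j)_{0<|j|\le K}$, and a set $B$ with $\nu_x(B)>0$, such that
\[
w_{-h}=w_h,\qquad M_{[-K,-1]}(w),\,M_{[1,K]}(w)\ge m,
\]
and such that $m(\ux)=m$ and $\omega(u_0\ux)$ extends $w$ for all $\ux\in B$. By Lemma~\ref{lem:force}, all extensions $\omega$ of $w$ with $M(\omega)\le m$ have the same value of $\omega_0$. By \eqref{eq:cont}, if $u$ is near $u_0$ then $\omega(u\ux)$ extends $w$ on a subset of $B$ of positive measure. By \eqref{eq:same}, $f(ux)$ takes the forced value for almost every such $u$.
\end{proof}

\section{Unboundedness in the absence of correlations}\label{sec:unb}

Let $\mathcal S\subset\Omega$ be the set of sequences $(\sq(\theta+j\alpha))_{j\in\Z}$ with $\theta,\alpha\in\R/\Z$. It is an analytic set, and so is measurable for every Borel measure. Frantzikinakis and Host \cite[\S1.4]{FH1} singled out these sequences as a model for $\lambda$ that they could not exclude. The next theorem shows that they are the only obstacle in our problem.

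\begin{theorem}\label{th:square}
Let $(X,\mu,T)$ be ergodic, and let $f:X\to\{\pm1\}$ satisfy $\E(f|R)=0$. Put $\omega=(f(x_j))_{j\in\Z}$. If $M(\omega)$ is essentially bounded with respect to $\nu$, then $(\omega_{hj})_{j\in\Z}\in\mathcal S$ almost surely.
\end{theorem}

We prove this in \S\S\ref{sec:rot}--\ref{sec:waves}, and deduce Theorem~\ref{th:general} in \S\ref{sec:end}.

\subsection{Reduction to a rotation}\label{sec:rot}
Let $f_1:Z\to[-1,1]$ be a Borel version of $\E(f|Z)$. It has mean zero on almost every coset of $Z^0$. Let $\kappa$ be the law of $h\beta$, with $\beta$ as in Lemma~\ref{lem:nu}(c). Since $Z^0$ is divisible, $\kappa$ is $Z^0$-invariant. For $z\in Z$ define
\[
\gamma(z)=\frac12+\frac12\int f_1(z-b)f_1(z+b)\,d\kappa(b).
\]
By Lemma~\ref{lem:nu}, the probability that $\omega_{-h}=\omega_h$, given $x_0$, is $\gamma(\pi x_0)$.

We call $z$ a \emph{centre} if $\gamma(z)=0$, that is, if
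\begin{equation}\label{eq:centre}
f_1(z+b)=-f_1(z-b)\in\{\pm1\}\qquad\text{for $\kappa$-a.e.\ }b.
\end{equation}
Suppose that $z$ and $z+v$ are both centres, where $v\in Z^0$. Comparing \eqref{eq:centre} at $(z,b)$ and at $(z+v,b+v)$ gives
\begin{equation}\label{eq:period}
f_1(z+b+2v)=f_1(z+b)\qquad\text{for $\kappa$-a.e.\ }b.
\end{equation}

\begin{lemma}\label{lem:null}
The set of centres has measure zero.
\end{lemma}
\begin{proof}
Suppose not. By Fubini's theorem there is a centre $z$ such that $z+v$ is a centre for a set of $v\in Z^0$ of positive measure, and $f_1$ has mean zero on $z+b+Z^0$ for $\kappa$-almost every $b$. The $v$ satisfying \eqref{eq:period} form a subgroup of $Z^0$ of positive measure. This subgroup is open, and so is all of $Z^0$. Since $2Z^0=Z^0$, it follows that $f_1(z+b)$ equals the mean of $f_1$ on $z+b+Z^0$ for $\kappa$-almost every $b$. Thus it is zero, contrary to \eqref{eq:centre}.
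\end{proof}

\begin{lemma}\label{lem:rot}
We have $f=f_1\circ\pi$ almost everywhere.
\end{lemma}
\begin{proof}
Put $e=f-\E(f|Z_2)$, $y_j=\omega_j\omega_{j+h}$, and $H=e(x_0)(\omega_{-h}+\omega_h)$. If $j\notin\{-h,0\}$, then $y_jH$ is a sum of two products. Each involves at most four coordinates, and contains $x_0$ only through $e(x_0)$. So $\int y_jH\,d\nu=0$ by Lemma~\ref{lem:nu}(b). For $K\ge h$ we obtain
\begin{equation}\label{eq:test}
\int H\sum_{|j|\le K}y_j\,d\nu=\int(fe)(x_0)\,(\omega_{-h}+\omega_h)^2\,d\nu=4\int fe\cdot(\gamma\circ\pi)\,d\mu.
\end{equation}
The function $\psi=-\limsup_{K}\sum_{0\le j<K}y_j$ is bounded, and $y_0=\psi\circ S-\psi$. Hence the sum on the left of \eqref{eq:test} equals $\psi\circ S^{K+1}-\psi\circ S^{-K}$. Its Ces\`aro means in $K$ tend to zero in $L^2(\nu)$, and so \eqref{eq:test} vanishes. Now $fe=1-f\,\E(f|Z_2)\ge0$, and $\gamma>0$ almost everywhere by Lemma~\ref{lem:null}. Thus $e=0$.

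We may therefore suppose that $X=Z_2$, and apply Lemma~\ref{lem:local}. Since $\nu$ is invariant under the diagonal action of $U$, we have $\gamma(x,u)=\gamma(\pi(ux))=\gamma(\pi x)$ for almost every $(x,u)$. For almost every $x$ this holds for all $u$, by continuity, and the value is positive. So $u\mapsto f(ux)$ is almost everywhere constant near each point of $U$. As $U$ is connected, the lemma follows.
\end{proof}

\subsection{Square waves}\label{sec:waves}
\begin{proof}[Proof of Theorem $\ref{th:square}$]
By Lemma~\ref{lem:rot} we may take $X=Z$ and $f=f_1$. The dual of $Z^0$ is countable and torsion-free, so it embeds in $\R$. Hence there is a continuous homomorphism $\iota:\R\to Z^0$ with dense image. Put $F_x(t)=f(x+\iota(t))$, and call $t$ \emph{central for $x$} if $x+\iota(t)$ is a centre. Let
\[
\Pi(x)=\{t\in\R: f(x+u+\iota(t))=f(x+u)\text{ for a.e.\ }u\in Z^0\}.
\]
This closed subgroup depends only on the coset $x+Z^0$. It is proper for almost every $x$, because $f$ has mean zero on the coset. Let $P(x)\in(0,\infty]$ be its least positive element, with $P(x)=\infty$ if there is none.

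For almost every $x$ the following hold.
\begin{enumerate}
\item[(a)] $F_x$ is almost everywhere constant on each open interval that contains no central point.
\item[(b)] $F_x$ has mean value zero on $(0,\infty)$.
\item[(c)] If $P(x)<\infty$, then $F_x(t+P(x))=F_x(t)$ for almost every $t$.
\end{enumerate}
Indeed, Lemma~\ref{lem:local} applies with $U=Z^0$ and $\gamma(x,u)=\gamma(x+u)$. It shows that, on almost every coset, the non-centres form an open set on which $f$ agrees almost everywhere with a locally constant function. Now (a) and (c) follow from Fubini's theorem, and (b) from the ergodic theorem.

Let $Q(x)>0$ be the essential supremum of $P(x+b)$ with respect to $\kappa$. If $t\ne t'$ are central for $x$, then \eqref{eq:period} and the $Z^0$-invariance of $\kappa$ show that $2(t'-t)\in\Pi(x+b)$ for $\kappa$-almost every $b$. Thus
\begin{equation}\label{eq:sep}
|t-t'|\ge Q(x)/2.
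\end{equation}
By (a) and (b), $F_x$ is therefore equal almost everywhere to a step function with infinitely many jumps, all of them central. In particular $Q(x)<\infty$. Since $x+b$ is uniform on $Z$, it follows that $P<\infty$ almost everywhere.

By (c), $F_x$ has two jumps at distance at most $P(x)/2$. So \eqref{eq:sep} gives $P(x)\ge Q(x)\ge P(x+b)$ for almost every $(x,b)$. The two outer terms have the same law, and hence equality holds. It follows that $P(x\pm b)=P(x)$ almost everywhere, and that consecutive jumps of $F_x$ are exactly $P(x)/2$ apart. Thus there is a unique $\theta(x)\in\R/\Z$ with
\[
F_x(t)=\sq\bigl(\theta(x)+t/P(x)\bigr)\quad\text{for almost every }t.
\]
Since $\theta(x+\iota(t))=\theta(x)+t/P(x)$, we have $f=\sq\circ\,\theta$ almost everywhere.

Write $P=P(x)$, and choose $t_0$ with $\theta(x)+t_0/P=0$ in $\R/\Z$. Then $t_0$ is a jump, so it is central. Using \eqref{eq:centre} with $b+\iota(s)$ in place of $b$, we have $F_{x+b}(t_0+s)=-F_{x-b}(t_0-s)$ for almost every $(b,s)$. As $\sq$ is odd almost everywhere, this reads
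\[
\sq\bigl(\theta(x+b)-\theta(x)+s/P\bigr)=\sq\bigl(\theta(x)-\theta(x-b)+s/P\bigr).
\]
Hence $\theta(x+b)-\theta(x)=\theta(x)-\theta(x-b)$ for almost every $(x,b)$. The same holds with $x+jb$ in place of $x$. So $(\theta(x+jb))_j$ is almost surely an arithmetic progression, and $(f(x+jb))_j\in\mathcal S$. By Lemma~\ref{lem:nu}(c) this sequence has the law of $(\omega_{hj})_j$.
\end{proof}

\subsection{Completion of the proofs}\label{sec:end}
\begin{proof}[Proof of Theorem $\ref{th:general}$]
Suppose that the supremum is a finite number $D$. Let $A:\N\to\{\pm1\}$ be a random sequence whose law is a weak limit point of the laws of $(a(dn))_n$, with $d$ uniform in $\Phi_i$. Then $\E A(m)A(n)=c(m,n)$, and $(A(qn))_n$ has the same law as $A$ for every $q\in\N$. Set $A(n)=1$ for $n\le0$. Choose $N_k\to\infty$ such that
\[
\sigma=\lim_{k\to\infty}\frac1{\log N_k}\sum_{n\le N_k}\frac1n\,\mathrm{law}(S^nA)
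\]
exists. This is an $S$-invariant probability measure on $\Omega$, and $M(\omega)\le2D$ almost surely. The hypothesis on $c$ makes the coordinates $\omega_j$ orthogonal, so
\begin{equation}\label{eq:orth}
\int\Bigl(\frac1K\sum_{k=1}^K\omega_{qk}\Bigr)^2d\sigma=\frac1K\qquad(q,K\ge1).
\end{equation}

To apply Lemma~\ref{lem:TT} we need a single sequence. Take independent copies $A_1,A_2,\ldots$ of $A$, and put $b(n)=A_i(n)$ when $(i-1)^2\le\log n<i^2$. Fix $q\ge1$ and a finite set $J$. Up to an error $O(\sqrt{\log N})$, the sum $\sum_{n\le N}n^{-1}\prod_{j\in J}b(qn+j)$ splits into $O(\sqrt{\log N})$ independent blocks, each of size $O(\sqrt{\log N})$. By Hoeffding's inequality and the Borel--Cantelli lemma, applied at the ends of the blocks, it is almost surely
\[
\sum_{n\le N}\frac1n\,\E\prod_{j\in J}A(qn+j)+o(\log N).
\]
Fix a $b$ for which this holds for all $q$ and $J$. The two limits in Lemma~\ref{lem:TT} are then $\int\prod_{j\in J}\omega_j\,d\sigma$ and $\int\prod_{j\in J}\omega_{pj}\,d\sigma$. The ordinary mean of the second over primes exists, by \eqref{eq:nu} for the ergodic components of $\sigma$. It must equal the mean with weights $1/p$, which by Lemma~\ref{lem:TT} is the first limit.

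Consequently $\sigma$ is the average, over its ergodic components $(\Omega,\mu,S)$, of the law of $(f(x_j))_j$ under the corresponding measure $\nu$, where $f(\omega)=\omega_0$. For almost every component we therefore have $M\le2D$ almost surely. We also have $\E(f|R)=0$, on letting $K\to\infty$ in \eqref{eq:orth}. Theorem~\ref{th:square} now shows that $(\omega_{hj})_j\in\mathcal S$ for $\sigma$-almost every $\omega$.

Keep only the multiples of $h$ in the definition of $\sigma$, and use the dilation invariance of $A$. This shows that the law of $(\omega_{hj})_j$ is at least $\sigma/h$. Hence $\sigma(\mathcal S)=1$.

If $\omega_j=\sq(\theta+j\alpha)$ with $\alpha$ irrational, then $\omega_j\omega_{j+h}$ has mean value $1-4\|h\alpha\|\ne0$, and so $M(\omega)=\infty$. Therefore $\sigma$-almost every $\omega$ is periodic. For some $q$, the sequences of period $q$ then have positive measure. This contradicts \eqref{eq:orth} when $K$ is large.
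\end{proof}

\begin{proof}[Proof of Theorem $\ref{th:class}$]
By Lemma~\ref{lem:pret} we may suppose that $g$ is not pretentious, so that neither (i) nor (ii) holds. Take $a=g$ and any multiplicative F{\o}lner sequence. Then $c(m,n)=g(m)g(n)$, and Lemma~\ref{lem:Tao} supplies the hypothesis of Theorem~\ref{th:general}. Since $g(dn)g(d(n+h))=g(n)g(n+h)$, we conclude that $C(x;g,h)$ is unbounded.
\end{proof}

\begin{remark}
The proof gives no rate of growth, and does not show that $C(x;\lambda,h)$ is unbounded in both directions. It also relies on the values being signs, so it does not classify the exceptional functions with values on the whole unit circle.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BHK}
V. Bergelson, B. Host, and B. Kra.
\newblock Multiple recurrence and nilsequences.
\newblock {\em Invent. Math.}, 160:261--303, 2005.

\bibitem{Fr}
N. Frantzikinakis.
\newblock Good weights for the Erd\H{o}s discrepancy problem.
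\newblock {\em Discrete Anal.}, Paper No.~8, 2020.

\bibitem{FH1}
N. Frantzikinakis and B. Host.
\newblock The logarithmic Sarnak conjecture for ergodic weights.
\newblock {\em Ann. of Math.}, 187:869--931, 2018.

\bibitem{FH2}
N. Frantzikinakis and B. Host.
\newblock Furstenberg systems of bounded multiplicative functions and applications.
\newblock {\em Int. Math. Res. Not.}, (8):6077--6107, 2021.

\bibitem{FHK}
N. Frantzikinakis, B. Host, and B. Kra.
\newblock The polynomial multidimensional Szemer\'edi theorem along shifted primes.
\newblock {\em Israel J. Math.}, 194:331--348, 2013.

\bibitem{HK}
B. Host and B. Kra.
\newblock Nonconventional ergodic averages and nilmanifolds.
\newblock {\em Ann. of Math.}, 161:397--488, 2005.

\bibitem{Klurman}
O. Klurman.
\newblock Correlations of multiplicative functions and applications.
\newblock {\em Compos. Math.}, 153:1622--1657, 2017.

\bibitem{Lichtman}
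J.~D. Lichtman.
\newblock Improved bounds for the binary Chowla conjecture.
\newblock arXiv:2611.28392, 2026.

\bibitem{MRT}
K. Matom\"aki, M. Radziwi{\l}{\l}, and T. Tao.
\newblock An averaged form of Chowla's conjecture.
\newblock {\em Algebra Number Theory}, 9:2167--2196, 2015.

\bibitem{OpenAI}
OpenAI.
\newblock Ordinary two-point correlations of multiplicative functions.
\newblock Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{TaoEDP}
T. Tao.
\newblock The Erd\H{o}s discrepancy problem.
\newblock {\em Discrete Anal.}, Paper No.~1, 2016.

\bibitem{Tao2}
T. Tao.
\newblock The logarithmically averaged Chowla and Elliott conjectures for two-point correlations.
\newblock {\em Forum Math. Pi}, 4:e8, 2016.

\bibitem{TT}
T. Tao and J. Ter\"av\"ainen.
\newblock The structure of logarithmically averaged correlations of multiplicative functions, with applications to the Chowla and Elliott conjectures.
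\newblock {\em Duke Math. J.}, 168:1977--2027, 2019.

\bibitem{WZ}
T.~D. Wooley and T.~D. Ziegler.
\newblock Multiple recurrence and convergence along the primes.
\newblock {\em Amer. J. Math.}, 134:1705--1732, 2012.

\bibitem{Ziegler}
T. Ziegler.
\newblock A non-conventional ergodic theorem for a nilsystem.
\newblock {\em Ergodic Theory Dynam. Systems}, 25:1357--1370, 2005.

\end{thebibliography}
\end{document}
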